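\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Siegel}{\operatorname{Siegel}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Quasipolynomial bounds with shifted prime difference]{Quasipolynomial bounds for sets lacking distinct degree progressions with shifted prime difference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
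We show that a subset of $\{1,\dots,N\}$ with no progression $x,x+P_1(p-1),\dots,x+P_{k-1}(p-1)$, $p$ prime, has size $O(N\exp(-(\log N)^c))$ whenever the polynomials have distinct degrees and vanish at the origin to distinct orders. For these families this improves the polylogarithmic bound of Krause, Mousavi, Tao and Ter\"av\"ainen, and also that of Shao and Wang for integer differences. The result extends to a class of polynomials with nonzero constant terms.

The proof has two parts. For every distinct degree family, a hypercontractive inequality reduces the problem to counting progressions modulo a power of one small modulus. For families with distinct orders of vanishing, we solve this local problem by proving a $p$-adic smoothing estimate that is uniform at small scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k\ge2$ and $P_1,\dots,P_{k-1}\in\Z[y]$. We say that a set $A$ of integers \emph{lacks shifted prime progressions} if there are no integer $x$ and prime $p$ for which
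\[
x,\quad x+P_1(p-1),\quad\dots,\quad x+P_{k-1}(p-1)
\]
are $k$ distinct elements of $A$. For polynomials with zero constant term, Wooley and Ziegler~\cite{WZ} strengthened the Bergelson--Leibman theorem~\cite{BL} by finding progressions of this form in every set of positive upper density. When the degrees are also distinct, Krause, Mousavi, Tao and Ter\"av\"ainen~\cite[Theorem~1.2]{KMTT} recently proved that a set $A\subseteq[N]=\{1,\dots,N\}$ lacking them satisfies
\begin{equation}\label{e:old}
|A|\ll N(\log N)^{-c}.
\end{equation}

\subsection{Main results}

Our first theorem replaces \eqref{e:old} by a quasipolynomial bound, provided that the lowest terms of the polynomials, as well as the highest, have distinct degrees.

\begin{theorem}[Distinct degrees and distinct orders]\label{t:main}
Let $P_1,\dots,P_{k-1}\in\Z[y]$ be nonconstant polynomials with distinct degrees and zero constant term, whose orders of vanishing at $0$ are distinct. There is $c>0$, depending on the polynomials, such that every $A\subseteq[N]$ lacking shifted prime progressions satisfies
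\begin{equation}\label{e:new}
|A|\ll N\exp\bigl(-(\log N)^c\bigr).
\end{equation}
\end{theorem}

This covers the progressions $x,x+(p-1),\dots,x+(p-1)^{k-1}$ of every length, all families of monomials of distinct degrees, and inhomogeneous families such as $y+y^4$, $y^2+y^3$, $y^3+y^5$. The bound is strong enough to find these progressions in any subset of the primes up to $N$ of relative density at least $\exp(-(\log N)^{c/2})$, once $N$ is large.

The treatment of polynomials with nonzero constant term is left open in~\cite{KMTT}. Theorem~\ref{t:main} is the case $z_\ell=0$ of the next result, which allows such polynomials.

\begin{theorem}[Nonzero constant terms]\label{t:inter}
Let $P_1,\dots,P_{k-1}\in\Z[y]$ be nonconstant polynomials with distinct degrees. Suppose that for every prime $\ell$ they have a common root $z_\ell\in\Z_\ell$, with $z_\ell\not\equiv-1\pmod\ell$, at which their orders of vanishing are distinct. Then \eqref{e:new} holds, for some $c>0$, for every $A\subseteq[N]$ lacking shifted prime progressions.
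\end{theorem}

For example, this applies to $x,x+h(p),\dots,x+h(p)^{k-1}$ whenever the nonconstant polynomial $h\in\Z[y]$ has a unit root modulo every positive integer.

Both theorems rest on a reduction that is valid for all distinct degree families. Put $P_0=0$, and for $E\subseteq\Z/Q\Z$ define the \emph{local count}
\[
\cL(E)=\E_{x,y\in\Z/Q\Z}\1_{(y+1,Q)=1}\prod_{i=0}^{k-1}\1_E(x+P_i(y)).
\]

\begin{theorem}[Reduction to the local count]\label{t:reduction}
Let $P_1,\dots,P_{k-1}\in\Z[y]$ be nonconstant polynomials with distinct degrees. Suppose that there is $C\ge1$ such that
\begin{equation}\label{e:local}
\cL(E)\ge\exp\bigl(-C(\log(2qn/\delta))^C\bigr)
\end{equation}
whenever $q\ge2$ is squarefree, $n\ge1$, and $E\subseteq\Z/q^n\Z$ has density $\delta>0$. Then \eqref{e:new} holds, for some $c>0$, for every $A\subseteq[N]$ lacking shifted prime progressions.
\end{theorem}

The local count is unchanged when one of the polynomials is subtracted from all of them, and our proof of \eqref{e:local} does not need distinct degrees. Hence Theorem~\ref{t:main} also holds if, for some $j$, the differences $P_i-P_j$ with $0\le i\le k-1$, $i\ne j$, have distinct orders at $0$.

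We do not prove \eqref{e:new} for every family covered by \eqref{e:old}. For $y$, $2y+y^2$, $3y+y^3$, say, the configuration is to first order an arithmetic progression when $y$ is $\ell$-adically small, and our proof of \eqref{e:local} does not apply. By Theorem~\ref{t:reduction}, that local estimate is the only missing ingredient. We also do not know whether a power saving holds in Theorem~\ref{t:main} when $k\ge3$.

\subsection{Previous work}

\subsubsection{Shifted prime differences}
For two-point configurations, power savings are due to Green~\cite{Green} for the difference $p-1$, and appear in the OpenAI preprint~\cite{OAI-primes} for polynomials of higher degree. For distinct degree progressions of length at least three, the best bound in the literature known to us is \eqref{e:old}. The paper~\cite{KMTT} also treats multiples of a fixed polynomial, which we do not consider.

\subsubsection{Integer differences}
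Peluse~\cite{Peluse} gave the first bounds for general distinct degree progressions. Polylogarithmic bounds were obtained by Peluse and Prendiville~\cite{PP} for $x,x+y,x+y^2$, and by Shao and Wang~\cite{SW} in general. Multidimensional versions for monomials, also polylogarithmic, are in~\cite{PPS,GMZ}. A set lacking all nontrivial progressions lacks those with shifted prime difference, so Theorem~\ref{t:main} improves the bounds of~\cite{PP,SW} for the families it covers.

For square differences, Green and Sawhney~\cite{GS} proved a quasipolynomial bound, and a power saving appears in~\cite{OAI-squares}. Quasipolynomial bounds for arithmetic progressions of every length appear in~\cite{OAI-AP}. We do not use the results of \cite{OAI-primes,OAI-squares,OAI-AP}.

\subsection{An overview of the proofs}

Suppose that $A$ has density about $e^{-L}$. The density increment argument of~\cite{KMTT} uses a modulus divisible by all primes up to $e^{O(L)}$, and raises this modulus to a fixed power at each of $O(L)$ steps. Either feature requires $\log N$ to be exponential in $L$. We use a much smaller modulus and do not iterate.

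\subsubsection{Reduction to the local count}
An extremal argument gives a squarefree $q\le\exp(L^{O(1)})$ such that, on many progressions of difference $q^n$, the set $A$ does not concentrate in any residue class to a modulus coprime to $q$. On such a progression, the part of the normalized indicator of $A$ with frequencies of denominator at most $R$ has high moments bounded by a very small power of $R$. This is a level-$d$ inequality. The use of such inequalities for polynomial differences is due to Green and Sawhney~\cite{GS}, building on~\cite{KLLM,KLM}.

The inverse theorem of Shao and Wang saves a fixed power of $R$ on frequencies of denominator about $R$. As a result, the primes not dividing $q$ change the count by at most a constant factor. The separation of the count into real and congruence variables is in the spirit of Krause, Mirek and Tao~\cite{KMT}. We model the primes and treat the Siegel zero as in~\cite{TT,KMTT}.

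\subsubsection{The local count}
For $p\mid q$ we take $y$ close to the common root. Since the orders of vanishing are distinct, the shifts $P_i(y)$ then have very different $p$-adic sizes. We show that each function in the count may be averaged at a scale slightly finer than its own shift. Following the strategy of Bourgain~\cite{Bourgain}, we then choose the size of $y$ so that these averages are almost invariant under the shifts. Using entropy, only $O(L)$ sizes need to be tried.

Smoothing estimates for distinct degree polynomials are known~\cite{KMPW,KMPWW}, but we need uniformity as $y$ approaches the root, where the leading terms become negligible. We exploit the separation of scales: a suitable differencing removes all the functions with larger shifts, which permits an induction on the length. What remains is a congruence between local frequencies, which we rule out by a sublevel set estimate. The passage from local frequencies to sublevel sets follows an idea of Christ~\cite{Christ}; see also~\cite{CDR}.

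\subsection{Organization of the paper}
Section~\ref{s:prelim} sets up the counting operators and the model for the primes. Section~\ref{s:uniform} contains the estimates for the primes not dividing $q$. Section~\ref{s:local} establishes \eqref{e:local} under the hypothesis of Theorem~\ref{t:inter}, and Section~\ref{s:proofs} completes the proofs.

\section{Notation and preliminaries}\label{s:prelim}

Put $m=k-1$ and $d_i=\deg P_i$. We order the polynomials so that $d_1<\dots<d_m=d$, and set $d_0=d_1$. Constants may depend on the polynomials. We write $e(x)=e^{2\pi ix}$, and $p$ always denotes a prime. If $f$ is supported on $[N]$, then $\|f\|_s=(\E_{x\le N}|f(x)|^s)^{1/s}$. Averages and norms of periodic functions, including Gowers norms, are taken over a common period.

\subsection{Counting operators}
For $f_i$ supported on $[N]$ and a weight $\omega$ on $[M]$, and for periodic $F_i$ and $\omega$, respectively, define
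\begin{align*}
T_\omega(f_0,\dots,f_m)&=\E_{x\le N}\E_{y\le M}\,\omega(y)\prod_{i=0}^mf_i(x+P_i(y)),\\
\cT_\omega(F_0,\dots,F_m)&=\E_{x,y}\,\omega(y)\prod_{i=0}^mF_i(x+P_i(y)).
\end{align*}
H\"older's inequality gives $|T_\omega|\le\|\omega\|_1\prod_i\|f_i\|_k$, where $\|\omega\|_1=\E_{y\le M}|\omega(y)|$. By \emph{truncating at height $B$} we mean replacing each $f_i$ by $f_i\1_{|f_i|\le B}$. If $s\ge k$ and all $\|f_i\|_s\le1$, this changes $T_\omega$ by at most
\begin{equation}\label{e:trunc}
k\|\omega\|_1B^{1-s/k}.
\end{equation}
The same holds for $\cT_\omega$. By \cite[Proposition~3.3]{KMTT}, there is $s_0=O(1)$ such that
\begin{equation}\label{e:gvn}
|T_\omega(f_0,\dots,f_m)|\ll\|\omega\|_{U^{s_0}[M]},\qquad
|\cT_\omega(F_0,\dots,F_m)|\ll\|\omega\|_{U^{s_0}}
\end{equation}
for all $N,M$ and all $1$-bounded functions. The second estimate follows from the first on taking $N=M^{d+1}\to\infty$.

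\subsection{Models for the primes}
Let $z=\lceil\exp((\log N)^{c_0})\rceil$, where $0<c_0<1/11$ is the constant fixed in~\cite{KMTT}, and put
\[
\nu_p(y)=\frac p{p-1}\1_{p\nmid y+1}.
\]
There is at most one primitive real character $\chi$ of conductor $q_{\Siegel}\le z$ whose $L$-function has a real zero $\beta\ge1-1/(1000\log z)$. Such a zero satisfies $1-\beta\gg1/q_{\Siegel}$ by \cite[Theorem~5.28]{IK}. The Siegel model of~\cite{TT} is given by
\[
\Lambda_{\Siegel}(y+1)=\bigl(1-(y+1)^{\beta-1}\chi(y+1)\bigr)\prod_{p\le z}\nu_p(y),
\]
where the term containing $\chi$ is omitted if there is no such character. By \cite[Proposition~4.6]{MTW}, in the form given in \cite[Lemma~3.1]{KMTT}, there is $c>0$ such that
\begin{equation}\label{e:primes}
\|\Lambda-\Lambda_{\Siegel}\|_{U^{s_0}[M+1]}\ll\exp(-(\log N)^{c})\qquad(N^{1/(3d)}\le M\le N).
\end{equation}
We shall replace this model by a short sum of functions with small periods.

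\begin{definition}
Let $q^*$ be odd and squarefree. For a squarefree multiple $r$ of $q^*$, put
\[
\psi_r(y)=\prod_{p\mid q^*}\Bigl(\frac{y+1}p\Bigr)\nu_p(y)\prod_{p\mid r/q^*}(\nu_p(y)-1).
\]
A \emph{sieve weight} is a function $\omega=\sum_{r\in\mathcal R}\psi_r$ with $\|\omega\|_1\le2$, where $\mathcal R$ is a finite set of squarefree multiples of some such $q^*$. We call the elements of $\mathcal R$ its \emph{moduli}.
\end{definition}

Note that $\psi_r$ has period $r$ and is bounded by $r$. It has mean zero unless $r=1$.

\begin{lemma}[Truncated Siegel model]\label{l:model}
There is $c_1>0$ with the following property. Let $N$ be large, let $N^{1/(3d)}\le M\le N$, and let $q\le z$ be even and squarefree. Then there is a weight
\[
\widetilde\Lambda(y)=\bigl(\omega_0(y)-(y+1)^{\beta-1}\chi_0(y+1)\omega_1(y)\bigr)\prod_{p\mid q}\nu_p(y)
\]
such that, for all $1$-bounded $f_i$ supported on $[N]$,
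\[
T_{\Lambda(\cdot+1)}(f_0,\dots,f_m)=T_{\widetilde\Lambda}(f_0,\dots,f_m)+O\bigl(\exp(-(\log N)^{c_1})\bigr).
\]
Here $\chi_0$ is a real character of modulus dividing $4q$, and $\omega_0,\omega_1$ are sieve weights whose moduli are coprime to $q$ and at most $\exp((\log N)^{1/5})$. Moreover $\E\omega_0=1$, and either $\E\omega_1=0$, or else $\omega_1=\omega_0$ and $1-\beta\gg1/q$.
\end{lemma}

\begin{proof}
By \eqref{e:gvn} and \eqref{e:primes} we may replace $\Lambda$ by $\Lambda_{\Siegel}$; the endpoint lost in the shift by $1$ is negligible. Let $t=\lceil(\log N)^{1/10}\rceil$, and let $\mathcal P$ be any set of primes up to $z$. Taylor's formula for the function $\lambda\mapsto\prod_{p\in\mathcal P}(1+\lambda(\nu_p-1))$ on $[0,1]$ gives
\[
\Bigl|\prod_{p\in\mathcal P}\nu_p-\sum_{\substack{V\subseteq\mathcal P\\|V|\le t}}\prod_{p\in V}(\nu_p-1)\Bigr|\ll\log z\sum_{\substack{V\subseteq\mathcal P\\|V|=t+1}}\prod_{p\in V}|\nu_p-1|.
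\]
Each term on the right has period at most $z^{t+1}\le\exp((\log N)^{1/5})$, and $\E|\nu_p-1|=2/p$. So the mean of the right side, over $[M]$ or over a full period, is at most
\[
(\log z)\,O(\log\log z)^{t+1}/(t+1)!\le e^{-2t}.
\]

Let $\omega_0$ be the truncated sum when $\mathcal P$ consists of the primes $p\le z$ not dividing $q$. If there is no Siegel zero, take $\omega_1=0$. Otherwise, since $q_{\Siegel}$ is the absolute value of a fundamental discriminant, we can write $\chi=\chi_0\cdot(\frac{\cdot}{q^*})$, where $q^*$ is squarefree and coprime to $q$ and the modulus of $\chi_0$ divides $4q$. Let $\omega_1$ be $\psi_{q^*}$ times the truncated sum for the primes $p\le z$ not dividing $qq^*$.

Then $\E_{y\le M}|\Lambda_{\Siegel}(y+1)-\widetilde\Lambda(y)|\le e^{-t}$, which gives the approximation. If $q^*>1$, then $\E\omega_1=0$. If $q^*=1$, then $\omega_1=\omega_0$ and $q_{\Siegel}\le4q$.
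\end{proof}

\subsection{Choosing a scale}
Fix $\eta=1/(12k)$. Let $E$ be an event of probability $\delta>0$ in a probability space, and let $\cF,\cF'$ be finite partitions with $\cF'$ refining $\cF$. Put $g=\E(\1_E\mid\cF)$ and $g'=\E(\1_E\mid\cF')$. We call the pair $(\cF,\cF')$ \emph{flat} for $E$ if $\E|g'-g|\le\eta\delta$.

\begin{lemma}[Flat pairs]\label{l:flat}
\textup{(i)} In a chain of successively finer partitions, at most $2\eta^{-2}\log(1/\delta)$ consecutive pairs fail to be flat.

\textup{(ii)} Suppose that $(\cF,\cF')$ is flat, and let $Z=\{g'<\eta\delta\}$. If $B$ is a union of atoms of $\cF'$ and $\PP(B\mid\cF)\le2\PP(Z\mid\cF)+\eta$ everywhere, then $\PP(B\cap E)\le\delta/(2k)$.
\end{lemma}

\begin{proof}
Pinsker's inequality for the probability densities $g'/\delta$ and $g/\delta$ gives
\[
(\E|g'-g|)^2\le2\delta\,\E g'\log(g'/g)=2\delta\,(\E g'\log g'-\E g\log g).
\]
Since $\E g\log g$ always lies between $\delta\log\delta$ and $0$, part (i) follows by summing along the chain. For (ii), flatness gives $\E g\1_Z\le\E g'\1_Z+\eta\delta\le2\eta\delta$. Therefore
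\[
\PP(B\cap E)=\E g'\1_B\le\eta\delta+\E g\1_B\le2\eta\delta+2\E g\1_Z\le6\eta\delta.\qedhere
\]
\end{proof}

\section{Inverse and moment estimates}\label{s:uniform}

\subsection{The inverse theorem}
We use the following result of Shao and Wang~\cite[Theorem~2.4]{SW}, as recorded in \cite[Lemma~3.4]{KMTT}. Let $\widetilde P_1,\dots,\widetilde P_m\in\Z[y]$ have zero constant term and degrees $d_1<\dots<d_m=d$. Suppose that all coefficients of $\widetilde P_i$ are $O(r^{d_i-1})$, and that its leading coefficient is a multiple of $r^{d_i-1}$. Let $M^dr^{d-1}\le N$ and $0<\rho<1/2$, and let $f_i$ be $1$-bounded functions on $[N]$ with
\[
\Bigl|\E_{x\le N}\E_{y\le M}f_0(x)\prod_{i=1}^mf_i(x+\widetilde P_i(y))\Bigr|\ge\rho.
\]
Then either $M\ll(r/\rho)^{O(1)}$, or for each $i\ge1$ there are a positive integer $r'\ll(r/\rho)^{O(1)}$ and a $1$-bounded function $\varphi$ such that
\[
\Bigl|\sum_xf_i(x)\varphi(x)\Bigr|\gg\rho^{O(1)}N,\qquad|\varphi(x+r'h)-\varphi(x)|\ll(r/\rho)^{O(1)}M^{-d_i}|h|
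\]
for all $x,h\in\Z$. We need a version for unbounded functions, with $y$ restricted to a progression.

\begin{lemma}[Inverse theorem on a progression]\label{l:inverse}
There are constants $C_1,s_1\ge1$ with the following property. Let $X\ge2$ and $X^{C_1}\le M\le N^{1/d}$. Let $Y$ be the intersection of an initial segment of $[M]$ with a residue class of modulus $r\le X$. Suppose that the $f_i$ are supported on $[N]$, that $\|f_i\|_{s_1}\le1$, and that $|T_{\1_Y}(f_0,\dots,f_m)|\ge1/X$. Then for each $0\le i\le m$ there is $r'\le X^{C_1}$ such that
\[
\sum_J\Bigl|\sum_{x\in J}f_i(x)\Bigr|\ge X^{-C_1}N
\]
for every partition of $[N]$ into sets $J$ that each lie in one class modulo $r'$ and have diameter at most $X^{-C_1}M^{d_i}$.
\end{lemma}

\begin{proof}
Suppose first that the functions are $1$-bounded and that $i\ge1$. Then $M/X\le|Y|\le2M/r$. Write $Y=\{b+ry:1\le y\le|Y|\}$ with $-r<b\le0$, and put
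\[
\widetilde P_j(y)=\frac{P_j(b+ry)-P_j(b)}r,\qquad\widetilde f_j(x)=f_j(a+rx+P_j(b)).
\]
These polynomials satisfy the coefficient conditions above. For $0\le a<r$, the functions are supported in a common interval of length $\widetilde N\ll N/r$, which we may take to be at least $|Y|^dr^{d-1}$. For some $a$, their normalized count is $\gg1/X$ in absolute value.

The cited theorem, transferred back to the original variable, gives $r'\le X^{O(1)}$ and a $1$-bounded $\varphi$ with $|\sum f_i\varphi|\ge X^{-O(1)}N$ and $|\varphi(x+r'h)-\varphi(x)|\le X^{O(1)}M^{-d_i}|h|$. Replacing $\varphi$ by a constant on each set $J$ proves the claim. For $i=0$, substitute $x-P_1(y)$ for $x$ and use the family $-P_1,P_2-P_1,\dots,P_m-P_1$, which has the same degrees.

For general functions, truncate at height $X$. If $s_1$ is large, \eqref{e:trunc} shows that the count remains at least $1/(2X)$ in absolute value. Divide the functions by $X$ and apply the bounded case with $X^{k+2}$ in place of $X$. Undoing the truncation changes the resulting sum over $J$ by at most $X^{1-s_1}N$, which is acceptable for large $s_1$.
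\end{proof}

\begin{lemma}[Decay at large denominators]\label{l:decay}
There are $c_2>0$ and $s_2\ge1$ such that the following holds. Let $\omega$ be a sieve weight, and let $F_0,\dots,F_m$ be periodic functions with $\|F_i\|_{s_2}\le1$. If all the frequencies of one of the $F_i$ have denominator greater than $R\ge1$, then $|\cT_\omega(F_0,\dots,F_m)|\ll R^{-c_2}$.
\end{lemma}

\begin{proof}
We may assume that $X=R^{1/C_1}$ is large. Let $F_i$ be the distinguished function; it has mean zero on every residue class of modulus $r'\le R$. Apply Lemma~\ref{l:inverse} to the functions $\frac12F_j\1_{[N]}$, with $N=M^{d+1}\to\infty$, partitioning $[N]$ into intervals of length about $M^{1/2}$ and then into classes modulo $r'$. The sum over $J$ is $o(N)$, so
\[
|\cT_{\1_{b+r\Z}}(F_0,\dots,F_m)|\ll1/X\qquad(r\le X).
\]
Put $D=X^{1/4}$ and write $\omega=\omega_{\le D}+\omega_{>D}$ according to the size of the modulus. It follows that $\omega_{\le D}$ contributes $O(D^3/X)=O(1/D)$.

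Next expand
\[
\|\omega_{>D}\|_{U^{s_0}}^{2^{s_0}}=\sum_{(r_v)}\E_{x,h}\prod_{v\in\{0,1\}^{s_0}}\psi_{r_v}(x+v\cdot h),
\]
where all $r_v>D$. Each term factors over the primes. The factor at $p\mid q^*$ is $O(p^{-1/2})$ by the Weil bound. At $p\nmid q^*$ it is $1$ if $p$ divides no $r_v$, and $0$ if it divides exactly one. Otherwise it is $O(p^{-2})$, because the vertices of a random cube are pairwise independent, $|\nu_p-1|\le1$, and $\E|\nu_p-1|=2/p$. Multiplying the absolute value of each term by $(r_{\mathbf0}/D)^{1/4}$, we bound the sum by
\[
D^{-1/4}\prod_{p\mid q^*}O(p^{-1/4})\prod_{p\nmid q^*}\bigl(1+O(p^{-7/4})\bigr)\ll D^{-1/4}.
\]
Thus $\|\omega_{>D}\|_{U^{s_0}}\ll D^{-\theta}$ with $\theta=2^{-s_0-2}$, while $\|\omega_{>D}\|_1\ll D^2$. Truncate at height $B=D^{\theta/(2k)}$. By \eqref{e:gvn} and \eqref{e:trunc}, the contribution of $\omega_{>D}$ is $O(B^kD^{-\theta}+D^2B^{1-s_2/k})$, which is $O(D^{-\theta/2})$ when $s_2$ is large.
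\end{proof}

\subsection{A hypercontractive inequality}
On a finite product of finite probability spaces, let $E_p$ denote averaging in the coordinate indexed by $p$. Put $D_p=1-E_p$ and $D_V=\prod_{p\in V}D_p$. The next lemma is a weak form of the global hypercontractive inequalities of~\cite{KLLM,KLM}. We include its short proof.

\begin{lemma}\label{l:hyper}
Let $g$ be real valued, with $D_Vg=0$ whenever $|V|>j$. Suppose that $\E_{x_{V^c}}|D_Vg|^2\le B^2$ for every $V$ and every value of $x_V$. Then $\|g\|_s\le(4s)^jB$ for all $s\ge2$.
\end{lemma}

\begin{proof}
Let $\rho=1/(2s)$. For vectors $a,b$ in a real Hilbert space, Taylor's formula gives
\[
\|a+\rho b\|^s\le\|a\|^s+s\rho\|a\|^{s-2}\langle a,b\rangle+\tfrac18\|b\|^2(\|a\|+\rho\|b\|)^{s-2}.
\]
The last term is at most $\|a\|^{s-2}\|b\|^2+\|b\|^s$. So if $b$ is random with mean zero, then
\[
\E\|a+\rho b\|^s\le(\|a\|^2+\E\|b\|^2)^{s/2}+\E\|b\|^s.
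\]
Put $\mathsf T=\prod_p(E_p+\rho D_p)$. Apply the last inequality to one coordinate at a time, the Hilbert space being $L^2$ of those earlier coordinates at which the first term was chosen. This gives, for every real $G$,
\[
\|\mathsf TG\|_s^s\le\sum_V\E_{x_V}\bigl(\E_{x_{V^c}}|D_VG|^2\bigr)^{s/2}.
\]
Take $G=\mathsf T^{-1}g$. By orthogonality, $\E_{x_{V^c}}|D_VG|^2\le\rho^{-2j}\E_{x_{V^c}}|D_Vg|^2$ and $\sum_V\|D_Vg\|_2^2\le2^j\|g\|_2^2$. Hence $\|g\|_s^s\le\rho^{-js}2^jB^s$.
\end{proof}

\subsection{Spread measures}
Fix
\[
\gamma=\min(c_2,1/C_1)/(12k).
\]
In this subsection $L$ is a sufficiently large even integer, $w=L^{3/\gamma}$, $K\ge w$, and $Q$ is divisible by every prime up to $w$. A \emph{long progression} is a progression with difference $Q$ and at least $K^{4L}$ terms.

\begin{definition}
A probability measure $\mu$ on a long progression $J$ is \emph{spread} if $\mu(x)\le e^L/|J|$ for all $x$, and $\mu(b+r\Z)\le r^{\gamma-1}$ for all $b$ and all $r\le K$ coprime to $Q$.
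\end{definition}

Write $\widehat\mu(\xi)=\sum_x\mu(x)e(-\xi x)$. Let $\Xi(R,Q)$ be the set of $\xi\in\Q/\Z$ whose denominator is at most $R$ and coprime to $Q$, and define the real periodic function
\[
F_{\mu,R}(x)=\sum_{\xi\in\Xi(R,Q)}\widehat\mu(\xi)e(\xi x).
\]

\begin{proposition}[Moment estimate]\label{p:level}
If $\mu$ is spread and $1\le R\le K$, then $\|F_{\mu,R}\|_L\ll R^{3\gamma}$. The same bound holds for the normalized $L$th moment norm on any long progression.
\end{proposition}

\begin{proof}
For $t\le R$ coprime to $Q$ and $b\in\Z/t\Z$, put
\[
\mu_{t,b}=t\1_{b+t\Z}\,\mu,\qquad g_{t,b}(x)=\sum_{\xi\in\Xi(R/t,Qt)}\widehat{\mu_{t,b}}(\xi)e(\xi x).
\]
The measure $\mu_{t,b}$ has mass at most $R^\gamma$, and $g_{1,0}=F_{\mu,R}$. Let
\[
B=\max_{t,b}\|g_{t,b}\|_2\ge1,\qquad j=\lfloor\log R/\log w\rfloor.
\]
Every denominator that occurs has at most $j$ prime factors, counted with multiplicity.

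Regard $g=g_{t,b}$ as a function with one coordinate for each prime, by the Chinese remainder theorem. Then $D_Vg$ is the sum of those terms of $g$ whose denominators are divisible by every prime in $V$. Group these terms by the largest divisor $t'$ of the denominator that is composed of primes in $V$. There are at most $\binom j{|V|}\le2^j$ values of $t'$. By M\"obius inversion, each group is a signed sum of $2^{|V|}$ expressions
\[
\sum_{\xi'}\sum_{\xi:\,t''\xi=0}\widehat{\mu_{t,b}}(\xi+\xi')e((\xi+\xi')x)=\sum_{\xi'}\widehat{\mu_{tt'',b'}}(\xi')e(\xi'x).
\]
Here $t''\mid t'$, the frequency $\xi'$ ranges over $\Xi(R/(tt'),Qtt')$, and $b'$ is congruent to $b$ modulo $t$ and to $x$ modulo $t''$. For fixed $x_V$, the right side is a subsum of $g_{tt'',b'}$, so its $L^2$ norm is at most $B$. Lemma~\ref{l:hyper}, with $4^jB$ in place of $B$, gives
\begin{equation}\label{e:moment}
\|g\|_L\le(16L)^jB.
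\end{equation}

The coefficients of $g$ have absolute sum at most $R^3$. The frequencies of $g^L$ have denominators at most $R^L$ and coprime to $Q$, so each nonzero one has average at most $R^L/|J|$ in absolute value on a long progression $J$. Consequently,
\begin{equation}\label{e:transfer}
\E_{x\in J}g(x)^L\le\|g\|_L^L+1.
\end{equation}
Now choose $t,b$ attaining the maximum $B$, and let $J$ be the progression carrying $\mu$. By H\"older's inequality, \eqref{e:moment} and \eqref{e:transfer},
\[
B^2=\sum_xg(x)\mu_{t,b}(x)\le R^\gamma\bigl(Re^L\,\E_{x\in J}g(x)^L\bigr)^{1/L}\ll R^{2\gamma}(16L)^jB.
\]
Hence $\|F_{\mu,R}\|_L\ll R^{2\gamma}(16L)^{2j}\le R^{3\gamma}$, since $(16L)^2\le w^\gamma$ and $w^j\le R$. The last assertion follows from \eqref{e:transfer}.
\end{proof}

\begin{corollary}[Counting with spread measures]\label{c:count}
If $\mu_0,\dots,\mu_m$ are spread and $\omega$ is a sieve weight, then
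\[
|\cT_\omega(F_{\mu_0,K},\dots,F_{\mu_m,K})-\E\omega|\le1/4.
\]
\end{corollary}

\begin{proof}
We have $F_{\mu_i,w}=1$. Raise the cutoff from $w$ to $K$ by factors of at most $2$, one function at a time. By Lemma~\ref{l:decay} and Proposition~\ref{p:level}, a step starting at $R$ changes the count by $O(R^{3k\gamma-c_2})$. The total change is $O(w^{-c_2/2})$, and $w$ is large.
\end{proof}

\section{Progressions modulo powers of a fixed modulus}\label{s:local}

In the first two subsections, $p$ is an arbitrary prime and all constants depend only on $d$. We give $\Z_p$ its Haar probability measure and put
\[
\kappa=d+2,\qquad U_p=1+p^\kappa\Z_p,\qquad\Pi_af(x)=\E_{v\in\Z_p}f(x+p^av).
\]
Congruences between polynomials are understood coefficientwise.

\subsection{A sublevel set estimate}
Let $G\in\Q_p[t]$ have degree at most $d$, and let $\|G\|>0$ be the largest $p$-adic absolute value of its coefficients. For $0<\sigma\le1$ we have the standard bound
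\begin{equation}\label{e:remez}
\PP_{t\in\Z_p}\bigl(|G(t)|_p\le\sigma\|G\|\bigr)\le d\sigma^{1/d}.
\end{equation}
Indeed, a set of larger measure contains $d+1$ points at mutual distances greater than $\sigma^{1/d}$, and Lagrange interpolation at them would give $\|G\|<\|G\|$.

\begin{lemma}\label{l:sublevel}
Let $1\le r\le d$ and $1\le D<d$, and let $e_1,\dots,e_D\in[d]$ be distinct. Let $\phi\in\Z_p[t]$ be congruent modulo $p^l$ to a unit multiple of $t^r$. Let $\Psi,b_1,\dots,b_D\colon\Z_p\to\Z_p$ be locally constant. For independent uniform $x\in\Z_p$ and $t\in U_p$, the probability that
\begin{equation}\label{e:sub}
\max_i|b_i(x)|_p\ge\frac1d\quad\text{and}\quad\Psi(x+\phi(t))\equiv\sum_{i=1}^Db_i(x)t^{e_i}\pmod{p^l}
\end{equation}
is $O(p^{\kappa-cl})$, where $c=c(d)>0$.
\end{lemma}

\begin{proof}
We may assume that $l\ge d\kappa$ and, after dilating by a unit, that $\phi\equiv t^r\pmod{p^l}$. Put
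\[
\lambda=p^{\lfloor l/(D+1)\rfloor},\qquad\sigma=|\lambda|_p^{1/4},\qquad u=x+\phi(t).
\]
By \eqref{e:remez}, the part of the event \eqref{e:sub} on which $|\Psi(u)|_p<\sigma$ has probability $O(p^\kappa\sigma^{1/d})$.

The difference quotients of $\phi$ on $U_p$ are congruent to $r$ modulo $p^\kappa$, so $\phi$ multiplies distances by $|r|_p\ge1/d$. The law of $(x,u)$ therefore has density at most $dp^\kappa$ on $\Z_p^2$. Let $\alpha_i=e_i/r$. For $u-x\in U_p$, define
\[
F_x(u)=\sum_ib_i(x)(u-x)^{\alpha_i}
\]
by the binomial series, which converges since $|\binom{\alpha_i}j|_p\le(2d)^j$. When $u=x+\phi(t)$, we have $|(u-x)^{\alpha_i}-t^{e_i}|_p\le dp^{-l}$. It is thus enough to show that
\[
\mathcal E=\{(x,u):u-x\in U_p,\ |\Psi(u)-F_x(u)|_p\le dp^{-l},\ |\Psi(u)|_p\ge\sigma\}
\]
has measure $O(\sigma^{1/(d(D+1))})$.

Choose $x,u,h_1,\dots,h_D\in\Z_p$ independently, and put $h_0=0$. By H\"older's inequality,
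\begin{equation}\label{e:all}
(x,u+\lambda h_j)\in\mathcal E\qquad(0\le j\le D)
\end{equation}
holds with probability at least $\PP(\mathcal E)^{D+1}$. Outside an event of probability $O(\sigma^{1/D})$, the $h_j$ are at mutual distances at least $\sigma^{1/D}$. Fix such $h_j$, and fix $u$. It remains to show that the set of $x$ satisfying \eqref{e:all} has measure $O(\sigma^{1/d})$.

Let $\sum_{j\le D}\pi_j(\lambda h)^j/j!$ be the polynomial in $h$ that agrees with $\Psi(u+\lambda h)$ at $h_0,\dots,h_D$. The numbers $\pi_j\in\Q_p$ do not depend on $x$, and $\pi_0=\Psi(u)$. If \eqref{e:all} holds, Taylor expansion shows that the polynomial
\[
\sum_{j\le D}\bigl(\pi_j-F_x^{(j)}(u)\bigr)(\lambda h)^j/j!
\]
has absolute value $O(|\lambda|_p^{D+1})$ at each of $h_0,\dots,h_D$. Lagrange interpolation then gives
\[
|\pi_j-F_x^{(j)}(u)|_p\ll\sigma^{-1}|\lambda|_p=\sigma^3\qquad(0\le j\le D).
\]
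The Euler operator $\prod_i((u-x)\partial_u-\alpha_i)$ annihilates $F_x$. It has the form $\sum_{j\le D}\beta_j(u-x)^j\partial_u^j$, where the $\beta_j$ are rationals of bounded height and $\beta_0=\prod_i(-\alpha_i)\ne0$. Hence
\[
\Bigl|\sum_{j\le D}\beta_j\pi_j(u-x)^j\Bigr|_p\ll\sigma^3.
\]
This is a fixed polynomial in $u-x$ whose constant term has absolute value $\gg\sigma$. The required bound follows from \eqref{e:remez}.
\end{proof}

\subsection{Smoothing at separated scales}

\begin{proposition}[Uniform $p$-adic smoothing]\label{p:smooth}
Let $1\le r_1<\dots<r_m\le d$ and $h,n\ge1$ be integers. Let $a_1,\dots,a_m\ge0$ be integers with $a_{i+1}\ge a_i+h$. Let $\phi_i\in\Z_p[t]$ satisfy $\phi_i\equiv\zeta_it^{r_i}\pmod{p^h}$ for units $\zeta_i$, and define
\[
S(f_0,\dots,f_m)=\E_{x\in\Z_p}\E_{t\in U_p}f_0(x)\prod_{i=1}^mf_i(x+p^{a_i}\phi_i(t)).
\]
Suppose that the $f_i$ are $1$-bounded and locally constant, and that $\Pi_{a_i+n}f_i=f_i$ for $i\ge1$. Then, for some $c=c(d)>0$,
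\[
|S(f_0,f_1,\dots,f_m)-S(f_0,\Pi_{a_1+h}f_1,\dots,\Pi_{a_m+h}f_m)|\ll(np)^2p^{-ch}.
\]
\end{proposition}

\begin{proof}
We assume the proposition for all smaller values of $m$; when $m=1$ this assumption is not used. Lower $n$ to $h$ in unit steps, one function at a time. By telescoping, it suffices to prove the following claim, with $l=\lfloor h/2\rfloor$: if $n>h$ and in addition $\Pi_{a_{i_0}+n-1}f_{i_0}=0$ for some $i_0\ge1$, then
\[
\varepsilon\coloneqq|S(f_0,\dots,f_m)|\ll np^{1-cl}.
\]
Assume $\varepsilon>0$, and write $Y\gtrsim1$ to mean $Y\gg(\varepsilon/np)^{O(1)}$. We must show that $p^{-l}\gtrsim1$, so we may suppose that $l\ge\kappa$.

Put $u_i=p^{a_i+n-l}$. A function $F=\Pi_{a_i+n}F$ decomposes as $\sum_{\theta\in\Z/p^l\Z}F_\theta$, where
\[
F_\theta(x)=\E_{v\in\Z_p}F(x+u_iv)e(-\theta v/p^l).
\]
We have $F_\theta(x+u_iv)=e(\theta v/p^l)F_\theta(x)$ and $\sum_\theta|F_\theta(x)|^2\le\|F\|_\infty^2$. Moreover, $\Pi_{a_i+n-1}F=0$ exactly when $F_\theta=0$ for all nonunits $\theta$.

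\emph{Passing to local characters.}
We show that each $f_i$ with $i\ge2$ can be replaced, in turn, by a function satisfying the same hypotheses and also
\begin{equation}\label{e:eigen}
f_i(x+u_iv)=e(\theta_i(x)v/p^l)f_i(x),
\end{equation}
while keeping $|S|\gtrsim1$. Here $\theta_i$ is constant on cosets of $p^{a_i}\Z_p$, and takes unit values if $i=i_0$.

Let $G$ be the $1$-bounded function for which $S(\dots,g,\dots)=\E\,gG$, with $g$ in position $i$. Let $\Pi=\Pi_{a_i+n}$ if $i\ne i_0$, and $\Pi=\Pi_{a_i+n}-\Pi_{a_i+n-1}$ if $i=i_0$. Put $F=\overline{\Pi G}$. Then $|F|\le2$. Since $\Pi f_i=f_i$, Cauchy--Schwarz gives $S(\dots,F,\dots)=\|F\|_2^2\gtrsim1$.

For $1\le j<i$ we have $a_i+n-l\ge a_j+n$, so $f_j$ is invariant under translation by $u_i\Z_p$. Average $x$ over these translations and remove $f_1,\dots,f_{i-1}$ by Cauchy--Schwarz. With $\Delta_vf(x)=f(x+u_iv)\overline{f(x)}$, we obtain
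\[
\E_v\,S'(\Delta_vf_0,\Delta_vF,\Delta_vf_{i+1},\dots,\Delta_vf_m)\gtrsim1,
\]
where $S'$ is the form for the indices $i,\dots,m$. As $i\ge2$, the induction hypothesis applies to $S'$ with any $h'\le h$ in place of $h$. Choose $h'$ with $p^{-h'}\gtrsim1$ so that its error term is at most half of this lower bound. If $h'>l$ we are done. Otherwise we conclude that
\[
\E_v\|\Pi_{a_i+h'}\Delta_vF\|_2^2\gtrsim1.
\]
Since $h'\le n-l$, we have $\Pi_{a_i+h'}\Delta_vF=\sum_\theta e(\theta v/p^l)\Pi_{a_i+h'}|F_\theta|^2$. The last average therefore equals
\[
\E_x\sum_\theta\bigl(\Pi_{a_i+h'}|F_\theta|^2(x)\bigr)^2\le4p^{h'}\,\E_x\max_\theta\Pi_{a_i}|F_\theta|^2(x).
\]
On each coset of $p^{a_i}\Z_p$ choose a maximizing value $\theta_i(x)$, which we can take to be a unit if $i=i_0$. The new function $f_i(x)=\frac12F_{\theta_i(x)}(x)$ is $1$-bounded, is fixed by $\Pi$, and satisfies \eqref{e:eigen}. With it in position $i$, the form equals
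\[
\E f_i\overline F=\tfrac12\E_x|F_{\theta_i(x)}(x)|^2\gtrsim1.
\]

\emph{The congruence between frequencies.}
Since $2(n-l)\ge n$ and $l\le h$,
\[
\phi_i(t+p^{n-l}v)\equiv\phi_i(t)+p^{n-l}v\,\zeta_ir_it^{r_i-1}\pmod{p^n}.
\]
Replace $t$ by $t+p^{n-l}v$, which preserves $U_p$. Decompose $f_1$ and average over $v$. By \eqref{e:eigen},
\[
\E_{x,t}\sum_\theta|f_{1,\theta}(x+p^{a_1}\phi_1(t))|\ge|S|\gtrsim1,
\]
where the sum is over the solutions $\theta$ of
\begin{equation}\label{e:stationary}
\zeta_1r_1\theta+\sum_{i\ge2}\zeta_ir_i\theta_i(x)t^{r_i-r_1}\equiv0\pmod{p^l}.
\end{equation}
There are at most $d$ solutions for each $(x,t)$. So, for some $\tau\gtrsim1$, there is with probability $\gtrsim1$ a solution with $|f_{1,\theta}(x+p^{a_1}\phi_1(t))|\ge\tau$.

At each point, at most $\tau^{-2}$ frequencies satisfy this inequality. List them in a fixed order and apply the pigeonhole principle to the position in the list. This gives a locally constant function $\theta_1$ such that, with probability $\gtrsim1$, the value $\theta=\theta_1(x+p^{a_1}\phi_1(t))$ solves \eqref{e:stationary} and is a unit if $i_0=1$.

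If $m=1$ this is impossible, because $p^l>r_1$. If $m\ge2$, then on this event one of the coefficients $\zeta_ir_i\theta_i(x)$, $i\ge2$, has absolute value at least $1/d$. This is immediate when $i_0\ge2$, and follows from \eqref{e:stationary} when $i_0=1$. Apply Lemma~\ref{l:sublevel} on each coset of $p^{a_1}\Z_p$, rescaled to $\Z_p$, with $\Psi=-\zeta_1r_1\theta_1$ and exponents $r_i-r_1$. It gives $p^{-l}\gtrsim1$, as required.
\end{proof}

\subsection{The local lower bound}

\begin{proposition}\label{p:local}
Let $P_1,\dots,P_m\in\Z[y]$ be nonzero polynomials of degree at most $d$ that satisfy the root condition of Theorem~\ref{t:inter}. Then \eqref{e:local} holds for some $C$.
\end{proposition}

\begin{proof}
Let $r_{p,i}$ be the order of $P_i$ at $z_p$. The first nonzero Taylor coefficient of $P_i$ at $z_p$ is the image in $\Z_p$ of one of finitely many nonzero algebraic numbers. Its valuation $v_{p,i}$ is therefore at most a constant $C_0$ independent of $p$.

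Regard $E$ as a subset of $\prod_{p\mid q}\Z_p$. Let $h\ge2C_0$ be an even integer, to be chosen below. Let $\cF_{i,j}$ be the partition into residue classes modulo $\prod_{p\mid q}p^{jhr_{p,i}}$. By Lemma~\ref{l:flat}(i), there is $1\le j\ll\log(2/\delta)$ such that $(\cF_{i,j},\cF_{i,j+1})$ is flat for every $1\le i\le m$. Put
\[
g_i=\E(\1_E\mid\cF_{i,j+1}),\qquad Y=\prod_{p\mid q}(z_p+p^{jh}U_p).
\]
The set $Y$ has measure $q^{-jh-\kappa}$, and $y+1$ is a unit for all $y\in Y$.

For $y\in Y$, translation by $P_i(y)$ preserves each atom of $\cF_{i,j}$ and permutes the atoms of $\cF_{i,j+1}$. So Lemma~\ref{l:flat}(ii) applies to the sets $\{x:g_i(x+P_i(y))<\eta\delta\}$. At least half of $E$ avoids all of them, whence
\begin{equation}\label{e:smoothed}
\E_x\E_{y\in Y}\1_E(x)\prod_{i=1}^mg_i(x+P_i(y))\ge\tfrac12\delta(\eta\delta)^m.
\end{equation}

For $p\mid q$, write $P_i(z_p+p^{jh}t)=p^{a_{p,i}}\phi_{p,i}(t)$ with $a_{p,i}=jhr_{p,i}+v_{p,i}$. Then $\phi_{p,i}$ is congruent modulo $p^{h/2}$ to a unit multiple of $t^{r_{p,i}}$. Since the orders are distinct, the numbers $a_{p,i}$ increase with $r_{p,i}$ and differ by at least $h/2$. Thus Proposition~\ref{p:smooth}, with parameter $h/2$, applies in the $p$-coordinate when all other coordinates are fixed.

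Applying it at each $p\mid q$, we may average the $i$th function over $\prod_{p\mid q}p^{a_{p,i}+h/2}\Z_p$ for every $i\ge1$, at a total cost $O(q(nq)^22^{-ch/2})$. The functions $\1_E$ and $g_i$ have the same average of this kind, because $a_{p,i}+h/2\le(j+1)hr_{p,i}$. For a suitable $h\ll\log(2qn/\delta)$, replacing every $g_i$ by $\1_E$ in \eqref{e:smoothed} therefore loses at most half of the lower bound. Hence
\[
\cL(E)\ge\tfrac14\delta(\eta\delta)^mq^{-jh-\kappa}\ge\exp\bigl(-O(\log^3(2qn/\delta))\bigr).\qedhere
\]
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:reduction}]
Let $c>0$ be sufficiently small, and let $N$ be sufficiently large in terms of $c$. Let $L$ be the least even integer with $L\ge2(\log N)^c$, and put
\[
\delta=e^{-L/2},\quad w=L^{3/\gamma},\quad K=\lfloor\exp((\log N)^{1/3})\rfloor,\quad n=\lceil\log_2K\rceil.
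\]
The exponents in bounds of the form $L^{O(1)}$ below do not depend on $c$. Suppose, for a contradiction, that $A$ lacks shifted prime progressions and $|A|\ge2\delta N$.

Let $K^\ell$ be the largest power of $K$ not exceeding $N$. The set $A$ has density at least $\delta$ on some interval of this length. After translating and restricting, we may assume that $N=K^\ell$ and $|A|\ge\delta N$; this changes $\log N$ by a factor $1+o(1)$. For a positive integer $H$, an \emph{$H$-block} is an interval $(iH,(i+1)H]$ with $i\in\Z$. Set $H=K^{\lfloor\ell/(2d)\rfloor}$.

\emph{Choosing the modulus.}
Let $W=\prod_{p\le w}p$ and $u=5/\gamma$. For a squarefree multiple $q\le K^2$ of $W$, an $H$-block $I\subseteq[N]$ and $a\in\Z/q^n\Z$, put
\[
\alpha_q(I,a)=\frac{q^n}H\,|A\cap I\cap(a+q^n\Z)|.
\]
Since $q^n=N^{o(1)}$, we have $\alpha_q\le2$. Also $\E_{I,a}\alpha_q\ge\delta$. Choose $q$ to maximize $q^{-1}\E\alpha_q^u$, and put $Q=q^n$. Comparison with $W$ shows that $\E\alpha_q^u\ge\delta^u$ and
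\begin{equation}\label{e:qsize}
q\le W(2/\delta)^u\le\exp(L^{O(1)})\le\min(z,K).
\end{equation}

Let $1<r\le K$ be coprime to $q$. Let $\mathcal B_r$ be the set of $(I,a)$ for which some class modulo $r$ contains more than a proportion $r^{\gamma-1}$ of $A\cap I\cap(a+Q\Z)$. The number $q'=q\prod_{p\mid r}p$ is admissible in the maximization, and $Qr\mid(q')^n$. By Jensen's inequality and maximality,
\[
r^{\gamma u-1}\,\E\1_{\mathcal B_r}\alpha_q^u\le\E\alpha_{q'}^u\le r\,\E\alpha_q^u.
\]
So all the $\mathcal B_r$ together carry at most a proportion $\sum_{r\ge2}r^{-3}<1/4$ of $\E\alpha_q^u$. The pairs with $\alpha_q<\delta/2$ carry at most another quarter. Call the remaining pairs \emph{good}. Their proportion $\delta_1$ satisfies
\[
\delta_1\ge\tfrac12(\delta/2)^u\ge e^{-O(L)}.
\]
For a good pair, the uniform probability measure $\mu_{I,a}$ on $A\cap I\cap(a+Q\Z)$ is spread on the long progression $I\cap(a+Q\Z)$. Define
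\[
f=\frac HQ\sum_{(I,a)\text{ good}}\mu_{I,a}.
\]
This function is supported on $A$, and $0\le f\le e^L$.

\emph{Choosing the scale.}
Let $\mathcal X\subseteq[N]\times\Z/Q\Z$ be the union of the sets $I\times\{a\}$ over the good pairs. It has density $\delta_1$. Let $\cF_{i,j}$ be the partition into sets $I\times\{a\}$ with $I$ a $K^{jd_i}$-block. Since $\ell\asymp(\log N)^{2/3}$ is much larger than $L$, Lemma~\ref{l:flat}(i) gives $\ell/(2d)<j\le\ell/d$ such that $(\cF_{i,j},\cF_{i,j-1})$ is flat for $\mathcal X$ for all $0\le i\le m$. Put
\[
H_i=K^{(j-1)d_i},\qquad g_i=\E(\1_{\mathcal X}\mid\cF_{i,j-1}),\qquad M=\lfloor\tau K^j\rfloor,
\]
and extend $g_i(x,a)$ by zero to $x\notin[N]$. Note that $H\mid H_i$. The constant $\tau>0$ is chosen so small that $|P_i(y)|\le\eta K^{jd_i}/2$ for all $y\le M$.

Fix $y\le M$, and let $B_i$ be the union of the atoms of $\cF_{i,j-1}$ that contain a point $(x,a)$ with $g_i(x+P_i(y),a)<\eta\delta_1$. Within an atom of $\cF_{i,j}$, at most a proportion $\eta$ of the finer atoms leave it, wholly or partly, under translation by $P_i(y)$. Each finer atom meets the translates of at most two finer atoms. Hence Lemma~\ref{l:flat}(ii) applies to $B_i$, and at least half of $\mathcal X$ avoids every $B_i$. The sets
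\[
E_{x,y}=\{a\in\Z/Q\Z:g_i(x+P_i(y),a)\ge\eta\delta_1\text{ for all }0\le i\le m\}
\]
thus have average density at least $\delta_1/2$. In particular, a proportion at least $\delta_1/4$ of them have density at least $\delta_1/4$. By \eqref{e:local} and \eqref{e:qsize},
\begin{equation}\label{e:mainterm}
\E_{x\le N}\E_{y\le M}\cL(E_{x,y})\ge\exp(-L^{O(1)}).
\end{equation}

\emph{The upper bound.}
Because $A$ lacks shifted prime progressions, $T_{\Lambda(\cdot+1)}(f,\dots,f)$ receives contributions only from higher prime powers $y+1$ and from the $O(1)$ values of $y$ at which two of the polynomials agree. It is therefore $O(M^{-1/3})$. With $\widetilde\Lambda$ supplied by Lemma~\ref{l:model}, we obtain
\begin{equation}\label{e:upper}
|T_{\widetilde\Lambda}(f,\dots,f)|\ll e^{kL}\exp(-(\log N)^{c_1})+M^{-1/3}.
\end{equation}

\emph{Passing to trigonometric polynomials.}
For $x\in[N]$ and $a\in\Z/Q\Z$, define the periodic function
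\[
F_i^{x,a}=\E_I\1_{(I,a)\text{ good}}\,F_{\mu_{I,a},K},
\]
where $I$ ranges over the $H$-blocks inside the $H_i$-block containing $x$. Put $F_i^{x,a}=0$ for $x\notin[N]$. Thus $F_i^{x,a}$ is $g_i(x,a)$ times a convex combination of functions $F_{\mu,K}$ with $\mu$ spread. Let
\[
f_i^\sharp(x)=F_i^{x,\,x\bmod Q}(x).
\]
Proposition~\ref{p:level} gives $\|f_i^\sharp\|_L\ll K^{3\gamma}$, and $f$ satisfies the same bound trivially.

Let $J$ be the intersection of an $H_i$-block with a class modulo $Q$. On $J$ we have
\[
f_i^\sharp(x)=\sum_{\xi\in\Xi(K,Q)}c_J(\xi)e(\xi x),\qquad c_J(\xi)=\frac Q{H_i}\sum_{x\in J}f(x)e(-\xi x),
\]
and $|c_J(\xi)|\le1$. Let $r\le K$ be coprime to $Q$. The sum of $f$ over $J\cap(b+r\Z)$ equals
\[
\frac{H_i}{Qr}\sum_{\xi:\,r\xi=0}c_J(\xi)e(\xi b).
\]
Summing geometric series shows that the sum of $f_i^\sharp$ differs from this by $O(K^3)$. So the absolute values of the sums of $f-f_i^\sharp$ over all the sets $J\cap(b+r\Z)$ add up to $O(NQK^4/H)=O(N^{1-1/(3d)})$.

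Put $X=K^{1/(2C_1)}$. Every $r'\le K$ divides $Qr$ for some $r$ as above, since $2^n\ge K$. Also $H_i\ll M^{d_i}/K$, so $H_i\le X^{-C_1}M^{d_i}$. Thus the conclusion of Lemma~\ref{l:inverse} fails for $f-f_i^\sharp$, even after division by a constant multiple of $K^{3\gamma}$. Replacing the functions one at a time, we get
\[
|T_{\1_Y}(f,\dots,f)-T_{\1_Y}(f_0^\sharp,\dots,f_m^\sharp)|\ll K^{3k\gamma}/X\le K^{-1/(4C_1)}
\]
for every set $Y$ allowed in that lemma. The factor $(y+1)^{\beta-1}$ is decreasing and at most $1$. Hence $\widetilde\Lambda$ is a linear combination of such functions $\1_Y$, with moduli $K^{o(1)}$ and coefficients of absolute sum $K^{o(1)}$. It follows that
\begin{equation}\label{e:sharp}
T_{\widetilde\Lambda}(f,\dots,f)=T_{\widetilde\Lambda}(f_0^\sharp,\dots,f_m^\sharp)+O(K^{-1/(5C_1)}).
\end{equation}

\emph{Separating the variables.}
Every factor in $T_{\widetilde\Lambda}(f_0^\sharp,\dots,f_m^\sharp)$ is bounded by $N^{o(1)}$. Replace $(x,y)$ by $(x+x',y+y')$ and average over $1\le x',y'\le M^{1/2}$. For fixed $y,x',y'$, the points $x+x'+P_i(y+y')$ and $x+P_i(y)$ lie in different $H_i$-blocks for only a proportion $O(K^dM^{-1/2})$ of the $x$. The factor $(y+1)^{\beta-1}$ changes by $O(M^{-1/2}\log M)$ on average. So, at a cost $O(M^{-1/3})$, we may evaluate this factor and all the blocks at $(x,y)$.

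For fixed $(x,y)$, what remains is a sum of $N^{o(1)}$ functions of $(x',y')$, each of size and period $N^{o(1)}$. We may therefore average over a complete period, at a further cost $O(M^{-1/3})$. The periods of the functions $F_i^{x,a}$, $\omega_0$ and $\omega_1$ are coprime to $Q$, while $4q\mid Q$. The Chinese remainder theorem now gives
\begin{equation}\label{e:factor}
T_{\widetilde\Lambda}(f_0^\sharp,\dots,f_m^\sharp)=\E_{x\le N}\E_{y\le M}\E_{a,b\in\Z/Q\Z}\,\Sigma(x,y,a,b)\prod_{p\mid q}\nu_p(b)+O(M^{-1/3}),
\end{equation}
where, with $F_i=F_i^{x+P_i(y),\,a+P_i(b)}$,
\[
\Sigma=\cT_{\omega_0}(F_0,\dots,F_m)-(y+1)^{\beta-1}\chi_0(b+1)\cT_{\omega_1}(F_0,\dots,F_m).
\]

\emph{The lower bound.}
Let $G=\prod_{i=0}^mg_i(x+P_i(y),a+P_i(b))$. Corollary~\ref{c:count} and multilinearity give
\[
|\cT_{\omega}(F_0,\dots,F_m)-G\,\E\omega|\le G/4\qquad(\omega=\omega_0,\omega_1).
\]
If $\E\omega_1=0$, then $\Sigma\ge G/2$. Otherwise $\omega_1=\omega_0$ and $1-\beta\gg1/q$, so
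\[
\Sigma\ge\tfrac34(1-2^{\beta-1})G\gg G/q.
\]
Moreover, $G\ge(\eta\delta_1)^k$ whenever all the points $a+P_i(b)$ lie in $E_{x,y}$, and $\prod_{p\mid q}\nu_p(b)\ge\1_{(b+1,Q)=1}$. By \eqref{e:qsize} and \eqref{e:mainterm}, the main term of \eqref{e:factor} is
\[
\gg q^{-1}(\eta\delta_1)^k\,\E_{x\le N}\E_{y\le M}\cL(E_{x,y})\ge\exp(-L^{O(1)}).
\]
Since $L\asymp(\log N)^c$, this contradicts \eqref{e:upper} and \eqref{e:sharp} when $c$ is small enough. Hence the original set satisfies $|A|<2\delta N\le2N\exp(-(\log N)^c)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:inter}]
Proposition~\ref{p:local} verifies the hypothesis of Theorem~\ref{t:reduction}, which gives Theorem~\ref{t:inter}. Taking $z_\ell=0$ for every prime $\ell$ gives Theorem~\ref{t:main}.
\end{proof}

\end{document}
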